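\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\mP}{\mathcal P}
\newcommand{\mF}{\mathcal F}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Controllability of quasi-linear Hamiltonian NLS equations\\ with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

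\begin{document}
\maketitle

\begin{small}
\textbf{Abstract.}
We prove exact internal controllability for arbitrary data of finite energy, for quasi-linear NLS equations on the circle whose Hamiltonian is given by a complete Riemannian metric and a potential bounded from below. The control time depends on the size of the data, and an example shows that it must. For the cubic NLS, of either sign, every positive time suffices. For general quasi-linear equations, Hamiltonian or not, we prove controllability in any time near every smooth trajectory, in $H^s$ with $s>5/2$.
\emph{MSC2020:} 35Q55, 93B05.
\end{small}

\bigskip

\emph{Contents.}
\ref{s:intro} Introduction ---
\ref{s:obs} Observability and linear controllability ---
\ref{s:damp} The damped equation ---
\ref{s:cubic} Translation of solutions of the cubic NLS ---
\ref{s:proofs} Proofs ---
\ref{s:A} Appendix A. Commutator estimates ---
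\ref{s:B} Appendix B. Uniqueness and stability.

\section{Introduction}\label{s:intro}

Let $\T:=\R/2\pi\Z$ and let $\om\subset\T$ be a nonempty open set. We study the control system
\begin{equation}\label{eq}
\pa_tu=J\nabla H(u)+f,\qquad H(u)=\int_\T L(x,u,u_x)\,dx,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\end{equation}
where $u(t,x)\in\R^2$, $L(x,u,p)$ is a real $C^\infty$ function and $\nabla$ is the $L^2$ gradient. A \emph{trajectory} is a distributional solution whose control $f$ vanishes for $x\notin\om$.

For $L=\frac12|p|^2+G$, system \eqref{eq} is the real form of the quasi-linear NLS considered by Baldi, Haus and Montalto \cite{BHM}. They proved that, if $G=O(|u|^3+|p|^3)$ at the origin, two sufficiently \emph{small} states of $H^{s_1}$ can be joined in any time. Their exponent $s_1>10$ is not explicit. The question addressed here is what remains true for large or rough data.

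Our main result concerns Lagrangians that are quadratic in the gradient,
\begin{equation}\label{quad}
L(x,u,p)=\tfrac12\,g(u)p\cdot p+V(x,u),
\end{equation}
where $g(u)$ is symmetric and positive definite. For example,
\begin{equation}\label{phys}
H(u)=\int_\T\Big(\tfrac12|u_x|^2+\big(\pa_x[h(|u|^2)]\big)^2+V(x,u)\Big)dx
\end{equation}
has this form, with $g\ge I$, for every smooth $h$. The choice $h(r)=r$ gives the superfluid film equation. We denote by $\|\cdot\|_s$ the norm of $H^s=H^s(\T,\R^2)$.

\begin{theorem}[Large data]\label{t:global}
Assume \eqref{quad}, where $g$ is a complete Riemannian metric on $\R^2$ and $V$ is bounded from below. For every $R>0$ and every integer $k\ge4$ there is $T_0>0$ with the following property. If $T\ge T_0$ and $\|u_{in}\|_1,\|u_{end}\|_1\le R$, then \eqref{eq} has a trajectory
\[
u\in C([0,T],H^1)\cap C((0,T),H^k),\qquad f\in L^2((0,T)\times\T),
\]
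such that
\begin{equation}\label{ends}
u(0)=u_{in},\qquad u(T)=u_{end}.
\end{equation}
If moreover $u_{in},u_{end}\in H^k$, then $u\in L^\infty((0,T),H^k)$, and $u$ is the only solution in this class with initial datum $u_{in}$ and control $f$.
\end{theorem}

For the cubic NLS, which is one of the two examples in \cite{BHM}, neither the size of the data nor the time is restricted.

\begin{theorem}[Large data in arbitrary time]\label{t:cubic}
Let $L=\frac12|p|^2+\frac\lm4|u|^4$, with $\lm\in\R\setminus\{0\}$. For every $T>0$ and all $u_{in},u_{end}\in H^1$, system \eqref{eq} has a trajectory $u\in C([0,T],H^1)$, with $f\in L^2((0,T)\times\T)$, that satisfies \eqref{ends}.
\end{theorem}

Both proofs use a local result which holds for the more general systems
\begin{equation}\label{gen}
\pa_tu=A(x,u,u_x)u_{xx}+\mathcal N(x,u,u_x)+f,\qquad \operatorname{tr}A\equiv0,
\end{equation}
with $A,\mathcal N$ smooth. System \eqref{eq} corresponds to $A=-JL_{pp}$.

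\begin{theorem}[Controllability near a trajectory]\label{t:local}
Let $T>0$ and $s>5/2$. Let $u_*\in C^\infty([0,T]\times\T)$ be a trajectory of \eqref{gen}, with control $f_*$, along which $\det A>0$. There are $\delta_*,C>0$ such that, if
$\delta:=\|u_{in}-u_*(0)\|_s+\|u_{end}-u_*(T)\|_s\le\delta_*$,
then some trajectory $u$, with control $f$, satisfies \eqref{ends} and
\[
\|u-u_*\|_{C([0,T],H^s)}+\|u-u_*\|_{L^2((0,T),H^{s+1/2})}+\|f-f_*\|_{L^2((0,T),H^{s-1/2})}\le C\delta .
\]
If the system is \eqref{eq}, $L_{pp}>0$ along $u_*$, and $s>3$, then $u$ is the only solution in $C([0,T],H^s)$ with initial datum $u_{in}$ and control $f$.
\end{theorem}

The setting of \cite{BHM} is the case $u_*=0$. The statement that one would most like to have is their theorem with the smallness assumption simply deleted. This is false, even in the class of Theorem \ref{t:global}.

\begin{proposition}[Obstructions]\label{p:obst}
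Assume that $\om$ is not dense. There are Lagrangians $L=\frac12|p|^2+G$ of the form \eqref{quad}, with $G=O(|u|^3+|p|^3)$ at the origin, that have the following properties for trajectories in $C([0,T],H^1)$.

$(i)$ For one of them, $g=I$, and some constant states cannot be steered to $0$ in any time.

$(ii)$ For another, $g$ is complete, $V\ge0$, and the time needed to steer the constant state $(0,M)$ to $0$ is at least $cM$, with $c>0$ independent of $M>0$.
\end{proposition}

Thus in Theorem \ref{t:global} the lower bound on $V$ cannot be dropped, and $T_0$ cannot be independent of $R$.

\begin{remark}
We do not know whether $T_0$ can be arbitrarily small when $g\ge I$, whether Theorem \ref{t:global} extends to coercive Lagrangians that are not quadratic in $p$, or whether the exponent $5/2$ is optimal. Uniqueness for the Cauchy problem is claimed only where stated. Where \cite{BHM} applies, it gives a more regular control, $f\in C([0,T],H^s)$. It also allows $G$ of finite smoothness, and gives higher regularity under smallness of a low norm only. We do not recover these refinements.
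\end{remark}

\subsection{Some related literature}

The closest work after \cite{BHM} is that of Iandoli and Niu \cite{IN}. They treat equations of type \eqref{phys} on $\T^d$, $d\ge2$, under the geometric control condition, for small data in $H^s$, $s>d/2+2$. They leave low regularity open for general nonlinearities. The results on water waves \cite{ABH,Zhu} also require small data, and we know of no earlier controllability theorem for quasi-linear NLS with large data. For comparison, local well-posedness of \eqref{eq} for general $L$ is proved in \cite{Ia} for $s>7/2$.

For the cubic NLS, large data can be controlled in a time that depends on their size. This is due to Dehman, G\'erard and Lebeau \cite{DGL} on surfaces and to Laurent \cite{La} in one dimension, and Le Balc'h and Martin \cite{LM} gave a logarithmic bound on the time in the defocusing case. Zhang and Li \cite{ZL} recently obtained arbitrary data in arbitrary time for globally Lipschitz and logarithmic nonlinearities. Nersesyan \cite{Ne} obtained small-time global controllability with bilinear controls, which act through a potential. To our knowledge, the problem solved by Theorem \ref{t:cubic} was open.

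Global controllability in the presence of many equilibria has been proved for semilinear waves by Joly and Laurent \cite{JL}, and for wave maps by Coron, Krieger and Xiang \cite{CKX}.

\subsection{Strategy of the proof}

For Theorem \ref{t:local} we allow the control to absorb high frequencies as fast as they enter $\om$. The linear problem then gains one derivative, as in Kato's local smoothing on the line, and a fixed point argument replaces the Nash--Moser scheme. Observability follows from multiplier estimates and the compactness--uniqueness method of \cite{BLR}.

Theorem \ref{t:global} follows the scheme ``stabilization plus local control'' of \cite{DGL,La,JL,CKX}. The main difficulty is that the energy is not known to control the regularity of large solutions of \eqref{eq}. We show that, once a damping is placed in $\om$, it controls every Sobolev norm at positive times. The proof uses a moving frame, as for Schr\"odinger maps \cite{CSU}, together with cubic corrections to the energy and an interaction Morawetz functional, ideas that we take from \cite{PV,IT}. The equilibria are then connected by a deformation argument of Lusternik--Schnirelmann type.

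Theorem \ref{t:cubic} is an application of Coron's return method \cite{Co}. A wave of frequency $N$ and amplitude of order $\sqrt N$, sent across the uncontrolled region, displaces any given solution, much as a fast soliton displaces a slow one in a collision. The displacement is small but does not depend on the solution. By iteration, the initial state is carried out of the uncontrolled region.

\subsection{Functional setting and the linearized problem}\label{s:set}

We write $\|\cdot\|=\|\cdot\|_0$, $L^pH^s=L^p((0,T),H^s)$, $CH^s=C([0,T],H^s)$, $\Lm=(1-\pa_{xx})^{1/2}$ and $\jp\xi=(1+|\xi|^2)^{1/2}$. Integrals without a domain are over $\T$. An \emph{operator of order $m$} is a family of matrix pseudo-differential operators in $x$ whose symbols are bounded in $S^m_{1,0}$, uniformly in $t$. We fix an open interval $\om_0$ and $\chi\in C_c^\infty(\om)$, with $0\le\chi\le1$ and $\chi=1$ near $\overline{\om_0}$.

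In the setting of Theorem \ref{t:local}, put $u=u_*+h$, $f=f_*+\chi\varphi$, $A_*=A(x,u_*,\pa_xu_*)$ and $B(h)=A(x,u,u_x)-A_*$. Then \eqref{gen} becomes
\[
Ph=B(h)h_{xx}+Q(h)+\chi\varphi,\qquad P=\pa_t-\pa_xA_*\pa_x-C_1\pa_x-C_0 .
\]
Here $C_0,C_1$ are smooth matrices, and $Q$ is a smooth function of $(t,x,h,h_x)$ that vanishes to second order at $(h,h_x)=0$. Equivalently,
\begin{equation}\label{z}
P_{B(h)}\Lm^sh=F(h)+\Lm^s(\chi\varphi),
\end{equation}
where
\[
P_B:=\Lm^sP\Lm^{-s}-\pa_xB\pa_x,\qquad
F(h):=\Lm^s(B(h)h_{xx})-\pa_x(B(h)\Lm^sh_x)+\Lm^sQ(h).
\]
Lemma \ref{l:comm}$(i)$ and the usual composition estimates give
\begin{equation}\label{F}
\|F(h)\|_{-1/2}\lesssim\|h\|_s\|h\|_{s+1/2}\qquad\text{if }\|h\|_s\le1 .
\end{equation}

\section{Observability and linear controllability}\label{s:obs}

In this section $s>5/2$, and $A_*(t,x)$ is a smooth traceless matrix with positive determinant. We consider operators
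\begin{equation}\label{P}
\mP=\pa_t-\pa_xA\pa_x-C\pa_x-R_0,\qquad A=A_*+B,
\end{equation}
where $C$ is a smooth matrix, $R_0$ has order $0$, and $B$ is traceless with
\begin{equation}\label{B}
\|B\|_{L^\infty H^{s-1}}+\|B_t\|_{L^2H^0}\le\eta .
\end{equation}
The number $\eta$ is small, and all constants are independent of $B$. By symbolic calculus $P_B$ has the form \eqref{P}, with $C=C_1+s\,\pa_xA_*$. So does $-P_B^*$, with $-A^T$ in place of $A$.

Replacing $J$ by $-J$ if necessary, we write $A=JS$ with $S$ symmetric and positive definite. Note that $SA=(\det S)J$. We set $Y=CH^0\cap L^2H^{1/2}$.

\begin{lemma}[Local smoothing]\label{l:mor}
Let $E$ have order $1$. There is a smooth weight $\vartheta(x)>0$ such that every $w\in L^2H^{3/2}$ solving $w_t=\pa_x(Aw_x)+Ew+F$, with $F\in L^2H^0$, satisfies
\[
\frac d{dt}\int\vartheta\,Jw\cdot w_x\ge c\|w_x\|^2-C\big(\|\chi w\|_1^2+\|w\|^2+\|F\|^2\big).
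\]
The weight and the constants can be chosen uniformly for $E$ in a bounded family.
\end{lemma}

\begin{proof}
The left side equals $\int Jw_t\cdot(2\vartheta w_x+\vartheta'w)$. The term $-\pa_x(Sw_x)$ of $Jw_t$ contributes
\[
\int(2\vartheta'S-\vartheta S_x)w_x\cdot w_x+\vartheta''Sw_x\cdot w .
\]
Since $[\sqrt\vartheta,E]$ has order $0$, we have $\|\sqrt\vartheta Ew\|\le K_0\|\sqrt\vartheta w_x\|+C_\vartheta\|w\|$, with $K_0$ independent of $\vartheta$. Choose $\vartheta$ with $\vartheta'=K\vartheta$ outside $\om_0$, where $K$ is large compared with $K_0$ and $\|S_x\|_{L^\infty}$, and apply Young's inequality.
\end{proof}

\begin{lemma}\label{l:weak}
If $\phi\in L^2H^{1/2}$ and $\mP\phi\in L^2H^{-1/2}$, then $\phi\in Y$ and
\begin{equation}\label{weak}
\|\phi\|_Y\lesssim\|\mP\phi\|_{L^2H^{-1/2}}+\|\chi\phi\|_{L^2H^{1/2}}+\|\phi\|_{L^2H^0}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\phi$ and $\phi_t$ belong to $L^2H^m$ for all $m$. Let $\rho(t,x)>0$ be smooth. Since $SA$ is antisymmetric,
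\[
\frac12\frac d{dt}\int\rho S\phi\cdot\phi=\frac12\int(\rho S)_t\phi\cdot\phi+\int M\phi_x\cdot\phi+\int\rho S(R_0\phi+\mP\phi)\cdot\phi,
\]
where $M=\rho SC-(\rho S)_xA$. Let $S_*,M_*$ be the values of $S,M$ for $B=0$. The antisymmetric part of $M_*$ is $(\rho\beta-\rho_x\det S_*)J$, for a smooth function $\beta$ that does not depend on $\rho$. We choose a periodic $\rho$ with $\rho_x/\rho=\beta/\det S_*$ outside $\om_0$. Then this part is supported in $\overline{\om_0}$ and contributes $O(\|\chi\phi\|_{1/2}^2)$.

The symmetric part of $M_*$ contributes $O(\|\phi\|^2)$, by an integration by parts. The matrix $M-M_*$ is $O(\eta)$ in $H^{s-2}$, and $s-2>1/2$, so it contributes $O(\eta\|\phi\|_{1/2}^2)$. Finally $\int|B_t||\phi|^2\lesssim\|B_t\|\,\|\phi\|\,\|\phi\|_{1/2}$. We integrate between two times and average over one of them, obtaining
\begin{equation}\label{en}
\|\phi\|_{CH^0}^2\lesssim\|\phi\|_{L^2H^0}^2+\|\chi\phi\|_{L^2H^{1/2}}^2+\eta\|\phi\|_Y^2+\|\mP\phi\|_{L^2H^{-1/2}}\|\phi\|_Y .
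\end{equation}

Next, $w=\Lm^{-1/2}\phi$ solves the equation of Lemma \ref{l:mor}, with $E$ independent of $B$ and
$F=\Lm^{-1/2}\mP\phi+\pa_x[\Lm^{-1/2},B]\phi_x$.
By Lemma \ref{l:comm}$(ii)$, $\|F\|\lesssim\|\mP\phi\|_{-1/2}+\eta\|\phi\|_{1/2}$. Also $|\int\vartheta Jw\cdot w_x|\lesssim\|\phi\|^2$ and $\|\chi w\|_1\lesssim\|\chi\phi\|_{1/2}+\|\phi\|$. Hence
\[
\|\phi\|_{L^2H^{1/2}}\lesssim\|\phi\|_{CH^0}+\|\chi\phi\|_{L^2H^{1/2}}+\|\mP\phi\|_{L^2H^{-1/2}}+\eta\|\phi\|_Y .
\]
Together with \eqref{en}, this gives \eqref{weak} for $\eta$ small.

In the general case, let $\Pi_n$ be smooth frequency cut-offs tending to the identity. By Lemma \ref{l:comm}$(ii)$ the commutators $[\Pi_n,\mP]$ are uniformly bounded from $H^{1/2}$ to $H^{-1/2}$, and they tend to $0$ on smooth functions. Thus $\mP\Pi_n\phi\to\mP\phi$ in $L^2H^{-1/2}$. By \eqref{weak}, $\Pi_n\phi$ is a Cauchy sequence in $Y$.
\end{proof}

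\begin{lemma}[Unique continuation]\label{l:uc}
Let $\psi\in L^2H^\sigma$, for some $\sigma\in\R$, solve $\psi_t=\pa_x(A_*\psi_x)+C\psi_x+C'\psi$, with $C,C'$ smooth matrices. If $\chi\psi=0$, then $\psi=0$.
\end{lemma}

\begin{proof}
For $0<\e\le1$, the function $w=\Lm^{\sigma-1/2}(1+\e\Lm)^{-1}\psi\in L^2H^{3/2}$ solves the equation of Lemma \ref{l:mor} with $B=0$, $F=0$, and $E$ in a bounded family. Since $\chi\psi=0$, we have $\|\chi w\|_1+\|w\|_{1/2}\lesssim\|\psi\|_\sigma$ uniformly in $\e$. We integrate the inequality of that lemma against a cut-off in time and let $\e\to0$. This gives $\psi\in L^2_{loc}((0,T),H^{\sigma+1/2})$. By iteration, and by the equation, $\psi$ is smooth for $0<t<T$.

Identify $J$ with $\ii$ and put $v=S_*^{1/2}\psi$. Cut the circle at a point $x_0\in\om_0$, use $y=\int_{x_0}^x(\det S_*)^{-1/4}$ as space variable, and extend $v$ by zero. Then $v$ is smooth on $(0,T)\times\R$, it is supported in a strip $0\le y\le y_1$, and
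\begin{equation}\label{ineq}
|\ii v_t+v_{yy}|\lesssim|v|+|v_y| .
\end{equation}
Fix $t_0\in(0,T)$ and let $\Phi=\gamma[\frac12(y+1)^2-\kappa(t-t_0)^2]$. The operator $e^\Phi(\ii\pa_t+\pa_{yy})e^{-\Phi}$ has symmetric part $\ii\pa_t+\pa_{yy}+\Phi_y^2$ and antisymmetric part $-2\Phi_y\pa_y-\Phi_{yy}-\ii\Phi_t$. Their commutator is $-4\gamma\pa_{yy}+4\gamma^3(y+1)^2-2\kappa\gamma$. Hence, for $\gamma$ large and $\tilde v$ compactly supported in the strip,
\[
\gamma\|e^\Phi\tilde v_y\|_{L^2}^2+\gamma^3\|e^\Phi\tilde v\|_{L^2}^2\lesssim\|e^\Phi(\ii\tilde v_t+\tilde v_{yy})\|_{L^2}^2 .
\]
Take $\tilde v=\zeta(t)v$, with $\zeta\in C_c^\infty(0,T)$ equal to $1$ near $t_0$. Choose $\kappa$ so large that $\Phi\le0$ on the support of $\zeta'v$. The right side of \eqref{ineq} is absorbed, and letting $\gamma\to\infty$ gives $v(t_0)=0$.
\end{proof}

\begin{lemma}[Linear controllability]\label{l:lin}
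Assume \eqref{B} with $\eta$ small. For $z_0,z_T\in H^0$ and $F\in L^2H^{-1/2}$ there are $z,\varphi$ with $P_Bz=F+\Lm^s(\chi\varphi)$, $z(0)=z_0$, $z(T)=z_T$, and
\[
\|z\|_Y+\|z_t\|_{L^2H^{-3/2}}+\|\varphi\|_{L^2H^{s-1/2}}\lesssim\|z_0\|+\|z_T\|+\|F\|_{L^2H^{-1/2}} .
\]
\end{lemma}

\begin{proof}
We first prove the observability inequality
\begin{equation}\label{obs}
\|\phi\|_Y\lesssim\|P_B^*\phi\|_{L^2H^{-1/2}}+\|\chi\Lm^s\phi\|_{L^2H^{1/2-s}}\qquad\forall\phi\in C^\infty([0,T]\times\T).
\end{equation}
If it fails for every $\eta$, there are $B_n\to0$ in the norm \eqref{B} and $\phi_n$ with $\|\phi_n\|_Y=1$ for which the right side tends to $0$. The sequence $\pa_t\phi_n$ is bounded in $L^2H^{-3/2}$, so a subsequence of $\phi_n$ converges in $L^2H^0$ to some $\phi$. Since $\|\chi\phi_n\|_{1/2}\lesssim\|\chi\Lm^s\phi_n\|_{1/2-s}+\|\phi_n\|$, estimate \eqref{weak} shows that $\phi\ne0$. But $\psi=\Lm^s\phi$ satisfies $P^*\psi=0$ and $\chi\psi=0$, which contradicts Lemma \ref{l:uc}.

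By \eqref{obs} and the Hahn--Banach theorem there is $(z,\varphi)\in L^2H^{1/2}\times L^2H^{s-1/2}$, with the required bound in this space, such that for all smooth $\phi$
\[
\int_0^T\big(\langle z,P_B^*\phi\rangle-\langle\varphi,\chi\Lm^s\phi\rangle\big)dt=\int_0^T\langle F,\phi\rangle dt+\langle z_0,\phi(0)\rangle-\langle z_T,\phi(T)\rangle .
\]
This is the weak form of the equation and of the two end conditions. The equation bounds $z_t$, and Lemma \ref{l:weak} bounds $\|z\|_Y$.
\end{proof}

\section{The damped equation}\label{s:damp}

In this section $L$ is as in Theorem \ref{t:global}. Adding $\chi(x)|u|^2$ and a constant to $V$ changes \eqref{eq} only in $\om$, so it does not change the set of trajectories. We may therefore assume $V\ge\chi|u|^2$.

If $H(u)\le R$, then $|u|\le C$ at some point of $\om_0$, and the loop $u$ has bounded length for the metric $g$. By completeness $u$ takes values in a fixed compact set, and therefore $\|u\|_1\le C(R)$.

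Let $a=\sqrt{\det g}$ and $\nu=\chi^2+\e$, with $0\le\e\le1$. We consider
\begin{equation}\label{damped}
u_t=\big(J-\nu\,a(u)g(u)^{-1}\big)\nabla H(u).
\end{equation}
The energy $H$ is nonincreasing along solutions, and for $\e=0$ the solutions are trajectories of \eqref{eq}.

\begin{proposition}\label{p:smooth}
Let $u$ be a smooth solution of \eqref{damped} on $[0,t_*)$, with $H(u(0))\le R$. For every integer $k\ge1$ and every $t_0>0$,
\[
\sup_{t_0\le t<t_*}\|u(t)\|_k\le C(R,k,t_0),\qquad \sup_{0\le t<t_*}\|u(t)\|_k\le C(k,\|u(0)\|_k).
\]
The constants do not depend on $\e$ or $t_*$.
\end{proposition}

\subsection{The equation in a moving frame}

The matrix $j=-Jg/a$ is a rotation by a right angle for the metric $g$. Fix a smooth $g$-orthonormal frame $(e_1,je_1)$ on $\R^2$, and use it to identify tangent vectors with complex numbers, so that $j=\ii$. The Levi-Civita derivatives along $u$ are $D=\pa_x+\ii\alpha[u_x]$ and $D_t=\pa_t+\ii\alpha[u_t]$, where $\alpha$ is a smooth real $1$-form. Set
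\[
\psi=u_x,\quad w=u_t,\quad W=\operatorname{grad}_gV,\quad\tau=D\psi-W,\quad\sigma=a\tau .
\]
Then $\nabla H=-g\tau$, and \eqref{damped} reads $w=(\ii+\nu)\sigma$. We have $D_t\psi=Dw$ and $[D_t,D]=\ii\Omega$, where $\Omega=d\alpha[w,\psi]$. Hence
\begin{equation}\label{tau}
D_t\tau=D^2w+O(\jp\psi^2|\tau|).
\end{equation}
We define the smooth complex function $\beta(u)$ by $da[X]=\Re(\beta X)$. The density $e=\frac12|\psi|^2+V$ of $H$ satisfies
\begin{equation}\label{e}
e_t=\pa_x\Re(\bar\psi w)-a\nu|\tau|^2 .
\end{equation}

\subsection{The estimate in $H^2$}

Put $\mu=\|\jp\psi\|_{L^\infty}^2$, $d=\|\sqrt\nu\,\tau\|$ and $d_1=\|\sqrt\nu\,D\sigma\|$. Since $\|\psi\|\lesssim1$, we have $\mu+\|u\|_2\lesssim1+\|\tau\|$. Primes on functionals denote time derivatives.

\begin{lemma}\label{l:three}
There are functionals $E,Q_0,Q_1$ of $u$ such that
\[
\Big|E-\int a|\tau|^2\Big|\lesssim(1+\|\tau\|)^{3/2},\qquad|Q_0|+|Q_1|\lesssim1+\|\tau\|,
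\]
and such that, at any time at which $\|\tau\|\lesssim N$ for a number $N\ge1$,
\begin{align}
E'&\le-d_1^2+C\mu N^2,\label{E}\\
Q_0'&\ge c\|\tau\|^2-C(dd_1+Nd^2+\mu N),\label{Q0}\\
Q_1'&\ge c\mu^3-C(dd_1+Nd^2+N^{5/2}).\label{Q1}
\end{align}
\end{lemma}

\begin{proof}
We shall use $\mu\lesssim N$ and the bounds
\[
\int\jp\psi^2|\tau|^2+\jp\psi^4|\tau|\lesssim\mu N^2,\qquad\int\jp\psi^3|\tau|\lesssim\mu N,\qquad\int\nu\jp\psi^2|\tau|^2\lesssim Nd^2 .
\]

\textsc{Proof of \eqref{E}.} By \eqref{tau},
\[
\frac d{dt}\int a|\tau|^2=-2d_1^2+\int a_t|\tau|^2+O(\mu N^2).
\]
Here $a_t|\tau|^2=a^{-1}\Re(\beta(\ii+\nu)\tau)|\sigma|^2$. Since $\tau=\psi_x+O(\jp\psi^2)$, an integration by parts gives
\[
\int a_t|\tau|^2=-\int a^{-1}\Re(\ii\beta\psi)\,\pa_x|\sigma|^2+O(\mu^{1/2}Nd_1+\mu N^2).
\]
To cancel the first term, we compute
\[
\frac d{dt}\int\beta\psi^2\bar\tau=\int\big(2\beta\psi\bar\tau Dw+\beta\psi^2\overline{D^2w}\big)+O(\mu N^2)
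=2\int\beta\psi\big(\bar\tau Dw-\tau\overline{Dw}\big)+O(\mu N^2).
\]
In the last step we used that $D(\beta\psi^2)-2\beta\psi\tau$ is a polynomial of degree at most $3$ in $\psi,\bar\psi$, with coefficients smooth in $(x,u)$, and we integrated its contribution by parts a second time. Now
\[
\bar\tau Dw-\tau\overline{Dw}=\ii a^{-1}\pa_x|\sigma|^2+O(\nu|\sigma||D\sigma|).
\]
Thus $E:=\int a|\tau|^2+\frac12\Re\int\beta\psi^2\bar\tau$ satisfies \eqref{E}.

\textsc{A momentum identity.} Write $\bar\psi\tau=p+\ii q$ with $p,q$ real. Let $\rho(t,x)$ be real and smooth, with $|\rho|\lesssim1$ and $|\rho_x|\lesssim\jp\psi^2$. By \eqref{tau},
$q_t=\Im(\bar\psi D^2w-\bar\tau Dw)+O(\jp\psi^3|\tau|)$.
Two integrations by parts give
\[
\int\rho q_t=\int\big(-2\rho\Im(\bar\tau Dw)+\rho_x\Im(\bar\tau w)+\rho_{xx}\Im(\bar\psi w)\big)+O(\mu N).
\]
We have $2\Im(\bar\tau Dw)=a^{-1}\pa_x|\sigma|^2+O(\nu|\sigma||D\sigma|)$ and $\Im(\bar\tau w)=a|\tau|^2$. Therefore
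\begin{equation}\label{mom}
\frac d{dt}\int\rho q=\int\big(\rho_tq+(2a\rho_x-a_x\rho)|\tau|^2+\rho_{xx}\Im(\bar\psi w)\big)+O(dd_1+\mu N).
\end{equation}

\textsc{Proof of \eqref{Q0}.} Take $\rho=\vartheta(x)\sqrt a$, where $\vartheta$ is smooth and periodic with $\vartheta'=1$ outside $\om_0$. Then $2a\rho_x-a_x\rho=2\vartheta'a^{3/2}$, and
\[
\rho_t=\frac{\vartheta}{2\sqrt a}\Re(\beta w),\qquad\rho_{xx}=\frac{\vartheta}{2\sqrt a}\Re(\beta\tau)+O(\jp\psi^2).
\]
Since $w=\ii a\tau+O(\nu|\tau|)$, it follows that
\[
\int\big(\rho_tq+\rho_{xx}\Im(\bar\psi w)\big)=\frac12\int\vartheta\sqrt a\,\Re(\beta\bar\psi\tau^2)+O(Nd^2+\mu N).
\]
On the other hand, for any smooth $\kappa(x,u)$,
\begin{align*}
\frac d{dt}\int\kappa\psi^2\bar\psi&=-2\int\kappa\big((\tau\bar\psi+\psi\bar\tau)w+\psi\tau\bar w\big)+O(\mu N)\\
&=-2\int\ii\kappa a\,\bar\psi\tau^2+O(Nd^2+\mu N).
\end{align*}
With $\kappa=\vartheta\beta/(4\ii\sqrt a)$ and $Q_0:=\int\rho q+\Re\int\kappa\psi^2\bar\psi$, the cubic terms cancel. Since $\int_{\om_0}|\tau|^2\le d^2$, we get \eqref{Q0}.

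\textsc{Proof of \eqref{Q1}.} Let $\rho$ be the primitive of $e-H/2\pi$ with zero average, and let $Q_1:=\int\rho q$. By \eqref{e},
\[
\rho_t=a(\nu p-q)+O(N+d^2),\qquad\rho_x=\tfrac12|\psi|^2+O(1),\qquad\rho_{xx}=p+O(\jp\psi).
\]
Moreover $\Im(\bar\psi w)=a(p+\nu q)$, $|\psi|^2|\tau|^2=p^2+q^2$ and $\int|a_x||\tau|^2\lesssim N^{5/2}$. In \eqref{mom} the terms $aq^2$ cancel, and we are left with
\[
Q_1'=2\int ap^2+O(dd_1+Nd^2+N^{5/2}).
\]
Finally $\pa_x|\psi|^2=2p+O(|\psi|)$, so $\mu^{3/2}\lesssim1+\int|\psi|\,\big|\pa_x|\psi|^2\big|\lesssim1+\|p\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:smooth} for $k=2$]
Let $\eta>0$ be small, let $N=N(t)$ be large, and set
\[
\mF=H+N^{-2}E-\eta N^{-1}\big(Q_0+N^{-3/4}Q_1\big).
\]
With $X=\|\tau\|/N$ we have $cX^2-\frac12\le\mF-H\le CX^2+\frac12$, and $0\le H\le R$. Hence $\mF\le R+1$ implies $\|\tau\|\lesssim N$, and $\mF=R+1$ implies $\|\tau\|\simeq N$, with constants independent of $\eta$. At a time when $\mF=R+1$, identity \eqref{e} and Lemma \ref{l:three} give
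\begin{align*}
\mF'\le{}&-cd^2-N^{-2}d_1^2-c\eta N-c\eta N^{-7/4}\mu^3\\
&+C\eta\big(N^{-1}dd_1+d^2\big)+C\big(\mu+N^{3/4}+|N'|/N\big).
\end{align*}
Fix $\eta$ so small that the first two terms absorb $C\eta(N^{-1}dd_1+d^2)$. By Young's inequality, $C\mu\le c\eta N^{-7/4}\mu^3+C_\eta N^{7/8}$. Thus
\[
\mF'\le-c\eta N+C_\eta N^{7/8}+C|N'|/N .
\]
This is negative for $N=K(1+1/t)$, and also for $N=K(1+\|\tau(0)\|)$, provided $K=K(R)$ is large. In both cases $\mF<R+1$ for small $t>0$, so $\mF$ never reaches $R+1$. Therefore $\|\tau\|\lesssim N$, and the two choices of $N$ give the two bounds.
\end{proof}

\subsection{Higher norms}

\begin{proof}[Proof of Proposition \ref{p:smooth} for $k>2$]
Assume that $\|u(t)\|_k$ is bounded for $t\ge t_1$, for some $k\ge2$. We estimate $\psi_k$, where $\psi_n:=D^n\psi$, and this bounds $\|u\|_{k+1}$. With $\zeta=a(\ii+\nu)$, differentiating $D_t\psi=D(\zeta\tau)$ gives
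\begin{equation}\label{psin}
D_t\psi_n=\zeta D^2\psi_n+(n+1)\zeta_xD\psi_n+r_n,\qquad n\ge1 .
\end{equation}
Here $r_n$ is a sum of monomials $\prod_i\pa_x^{m_i}u$, with coefficients smooth in $(x,u)$, $1\le m_i\le n+1$ and $\sum m_i\le n+3$. The factors with $m_i=1$ are bounded. If two other factors occur, we apply the Gagliardo--Nirenberg inequality to $u_{xx}$. If three or more occur, we apply it to $u_x$. This gives
\[
\|r_n\|\lesssim(1+\|u_{xx}\|_{L^\infty})(1+\|u\|_{n+1}).
\]
Suppose that $\|\psi_k\|\lesssim N$ at a given time. Then $\|u_{xx}\|_{L^\infty}\lesssim N^{1/2}$, $\|r_{k-1}\|\lesssim N^{1/2}$ and $\|r_k\|\lesssim N^{3/2}$. Now let $d=\|\sqrt\nu\,\psi_k\|$, $d_1=\|\sqrt\nu\,\psi_{k+1}\|$ and $E_n=\int a^n|\psi_n|^2$. We have
\[
a^n\big(\zeta D^2+(n+1)\zeta_xD\big)=(\ii+\nu)Da^{n+1}D+(n+1)\nu_xa^{n+1}D
\]
and $|\nu_x|\lesssim\sqrt\nu$. Hence
\[
E_{k-1}'\le-cd^2+CN^{1/2},\qquad E_k'\le-cd_1^2+CN^{5/2}.
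\]
Let $v=\psi_{k-1}$ and $Q=\int\vartheta(x)\Im(\bar vDv)$. By \eqref{psin},
\begin{align*}
Q'&=-\int\Im\big((2\vartheta\overline{Dv}+\vartheta'\bar v)D_tv\big)+\int\vartheta\,\Omega|v|^2\\
&=\int\big(2\vartheta'a-(2k-1)\vartheta a_x\big)|\psi_k|^2+O(dd_1+N^{3/2}).
\end{align*}
Since $a_x$ is bounded, a weight $\vartheta>0$ with $\vartheta'/\vartheta$ large outside $\om_0$ gives
$Q'\ge c\|\psi_k\|^2-C(d^2+dd_1+N^{3/2})$.

We repeat the previous argument with $\mF=E_{k-1}+N^{-2}E_k-\eta N^{-1}Q$, and with an upper bound for $E_{k-1}$ in place of $R$. At the critical level, $\mF'\le-c\eta N+CN^{1/2}+C|N'|/N$. The choices $N=K(1+1/(t-t_1))$ and $N=K(1+\|\psi_k(t_1)\|)$ complete the induction.
\end{proof}

\subsection{The damped flow}

For $\e>0$ the principal coefficient of \eqref{damped} has eigenvalues $a(\nu\pm\ii)$, so the system is parabolic in the sense of Petrowski. Smooth data then have a smooth local solution, which can be continued as long as its $H^3$ norm is bounded \cite[Ch.~15, \S8]{Ta}. By Proposition \ref{p:smooth} the solution is global. Letting $\e\to0$, we get a global smooth solution for $\e=0$, which is unique by Lemma \ref{l:stab}.

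We denote this solution by $S_tu(0)$. By Lemma \ref{l:stab}, Proposition \ref{p:smooth} and interpolation, $S_t$ is continuous on $C^\infty(\T)$. Its fixed points include the critical points of $H$.

All of this holds with $-J$ in place of $J$, and defines a second flow $S_t^-$. The orbits of $S^-$, run backward in time, are trajectories of \eqref{eq}.

\begin{lemma}[Rough data]\label{l:rough}
For $\e=0$ and $u_0\in H^1$, equation \eqref{damped} has a solution $u\in C([0,\infty),H^1)$ with $u(0)=u_0$. It is smooth for $t>0$, it satisfies $H(u(t))\le H(u_0)$ and the bounds of Proposition \ref{p:smooth}, and its control is in $L^2((0,T)\times\T)$ for every $T$.
\end{lemma}

\begin{proof}
Approximate $u_0$ by smooth data, in $H^1$, and in $H^k$ if $u_0\in H^k$. The solutions are bounded in $L^\infty H^1$ and their time derivatives in $L^\infty H^{-1}$. A subsequence converges locally uniformly for $t\ge0$, and in $C^\infty_{loc}$ for $t>0$. As $t\to0$, the limit $u(t)$ tends to $u_0$ uniformly and weakly in $H^1$. Since $H(u(t))\le H(u_0)$, the convergence is strong. Finally, \eqref{e} bounds $\int_0^\infty\|\chi\tau\|^2dt$.
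\end{proof}

\begin{lemma}\label{l:lasalle}
Let $u_n$ be smooth, with $H(u_n)$ bounded and $H(u_n)-H(S_2u_n)\to0$. Then a subsequence of $S_2u_n$ converges in $C^\infty$ to a critical point of $H$. The same holds for $S^-$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:smooth}, a subsequence of the orbits converges in $C^\infty([1,2]\times\T)$ to some $u$. By \eqref{e}, $\chi\tau=0$ for this limit. Thus $u_t=J\nabla H(u)$ and $\chi u_t=0$. The function $u_t$ solves the linearized equation, so $u_t=0$ by Lemma \ref{l:uc}.
\end{proof}

\section{Translation of solutions of the cubic NLS}\label{s:cubic}

In the unknown $u_1-\ii u_2$, the uncontrolled equation of Theorem \ref{t:cubic} is
\begin{equation}\label{nls}
\mathcal Lu=\lm|u|^2u,\qquad\mathcal L:=\ii\pa_t+\pa_{xx}.
\end{equation}
We consider it on rectangles, with no boundary conditions. For a compact interval $I$ we set $I_X=\bigcup_{0\le r\le1}(I-rX)$.

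\begin{proposition}\label{p:shift}
For all $T,\ell>0$ there is $X_0>0$ with the following property. Let $I\subset[-\ell,\ell]$ be a compact interval, let $|X|\le X_0$ with $\lm X>0$, and let $v$ be a smooth solution of \eqref{nls} on $[0,T]\times I_X$. For every $\delta>0$ there are $\alpha\in\R$ and a smooth solution $u$ on $[0,T]\times I$ such that
\[
\|u(0)-v(0)\|_{C^3(I)}+\|u(T)-e^{\ii\alpha}v(T,\cdot-X)\|_{C^3(I)}<\delta .
\]
\end{proposition}

It is essential that $X_0$ does not depend on $v$. We may assume $|X|\le1$. Fix a real $k_0\in C_c^\infty(0,T)$ with $2|\lm|\int k_0^2\,dt=1$. Put $k=|X|^{1/2}k_0$, $K=k^2$ and $X(t)=2\lm\int_0^tK$, so that $X(T)=X$. For $N$ large we write $u=e^{-\ii NX(t)}U$. Then \eqref{nls} becomes
\begin{equation}\label{U}
\mathcal LU+2\lm NKU=\lm|U|^2U .
\end{equation}

\subsection{An approximate solution}

Let $\e=N^{-1/2}$ and $\theta=Nx-N^2t$. We look for
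\[
U=\e^{-1}a\,e^{\ii\theta}+y+\e^2\sum_{n\ne0,1}z_ne^{\ii n\theta},\qquad a=(k+\e^2b)\,e^{\ii\lm Kx/2},
\]
where $b,y,z_n$ are formal power series in $\e$ with coefficients in $C^\infty([0,T]\times I)$. We use the identity
\[
\mathcal L(ze^{\ii n\theta})=\big((n-n^2)N^2z+2\ii nNz_x+\mathcal Lz\big)e^{\ii n\theta}.
\]
Below, $O(\e)$ stands for $\e$ times a polynomial, with smooth coefficients, in $\e$, the unknowns, their conjugates and their derivatives. The harmonics $n\ne0,1$, $n=1$ and $n=0$ of \eqref{U} give
\begin{align}
(n-n^2)z_n&=\lm a^2\bar y\,\delta_{n,2}+O(\e),\label{wn}\\
2\ii a_x+2\lm Ka-\lm|a|^2a&=\e^2\big(2\lm|y|^2a-\mathcal La+O(\e)\big),\notag\\
\mathcal Ly&=2\lm\e^{-2}(|a|^2-K)y+\lm|y|^2y+\lm a^2\bar z_2+O(\e).\notag
\end{align}
Substituting the expressions of $a$ and $z_2$, the last two equations become
\begin{align}
2\ii b_x-2\lm K\Re b&=-\ii k'+k\big(2\lm|y|^2+\tfrac12\lm K'x+\tfrac14\lm^2K^2\big)+O(\e),\label{w1}\\
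\mathcal Ly&=\lm|y|^2y+\big(4\lm k\Re b-\tfrac12\lm^2K^2\big)y+O(\e).\label{w0}
\end{align}

This system is triangular at each order in $\e$. At order $0$, the imaginary part of \eqref{w1} is solved by $\Re b^{(0)}=-k'x/2$. The potential in \eqref{w0} is then $-\lm K'x-\frac12\lm^2K^2$, and \eqref{w0} is solved by
\begin{equation}\label{y0}
y^{(0)}=e^{\ii(\lm Kx+\Gamma(t))}\,v(t,x-X(t)),\qquad\Gamma(t)=-\tfrac12\lm^2\int_0^tK^2 .
\end{equation}
The real part of \eqref{w1} gives $\Im b^{(0)}$ by integration in $x$, and \eqref{wn} gives $z_n^{(0)}$.

At order $j\ge1$ we determine $\Re b^{(j)}$, $y^{(j)}$, $\Im b^{(j)}$ and $z_n^{(j)}$, in this order. The integrations in $x$ start from an endpoint of $I$, with value $0$. The equation for $y^{(j)}$ has the form $\mathcal Ly^{(j)}=c_1y^{(j)}+c_2\overline{y^{(j)}}+c_3$. We solve it by extending the $c_i$ to $C_c^\infty(\R^2)$ and solving the Cauchy problem on the line.

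At each order only finitely many $z_n^{(j)}$ are nonzero. Every term in \eqref{wn} and \eqref{w1} contains one of $k,b,z_n$, or a conjugate or derivative of them. By induction, $b^{(j)}$ and $z_n^{(j)}$ vanish for $t$ outside the support of $k$.

Truncating the series at a sufficiently high order, we get a function $U_N$ that solves \eqref{U} up to a remainder $\mathcal R_N$, which is a finite sum of terms $\e^jc(t,x)e^{\ii n\theta}$ with $j\ge12$. By \eqref{y0}, as $N\to\infty$,
\begin{equation}\label{endN}
U_N(0)\to v(0),\qquad U_N(T)\to e^{\ii\Gamma(T)}v(T,\cdot-X)\qquad\text{in }C^3(I).
\end{equation}

\subsection{Correction to an exact solution}

\begin{proof}[Proof of Proposition \ref{p:shift}]
Let $\gamma\ge1$. The function $U=U_N+e^{\gamma t}h$ solves \eqref{U} if
\begin{equation}\label{h}
(\mathcal L+\ii\gamma)h=\mathcal Vh+\lm e^{\gamma t}(2U_N|h|^2+\overline{U_N}h^2)+\lm e^{2\gamma t}|h|^2h-e^{-\gamma t}\mathcal R_N,
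\end{equation}
where $\mathcal Vh=2\lm(|U_N|^2-NK)h+\lm U_N^2\bar h$. Write $h^\#$ for either $h$ or $\bar h$. Then $\mathcal Vh$ is the sum of
\begin{equation}\label{lead}
N\lm Ke^{\ii\lm Kx}e^{2\ii\theta}\bar h
\end{equation}
and of finitely many terms $N^{1/2}c\,e^{\pm\ii\theta}h^\#$ and $\e^jc\,e^{\ii n\theta}h^\#$, with $j\ge0$ and $c(t,x)$ smooth and independent of $N,\gamma$.

We extend all the slowly varying coefficients in \eqref{h}, including the exponentials in $\gamma t$, from $[0,T]\times I$ to functions in $C_c^\infty(\R\times(-\ell-1,\ell+1))$. In \eqref{lead} we do so by a fixed cut-off in $x$.

\textsc{The spaces.} Let $\zeta=(\tau,\xi)$ be dual to $(t,x)$, and set
\[
m(\zeta)=\gamma+|\xi|+|\tau+\xi^2|,\qquad\varpi(\zeta)=\jp{(\tau/N^2,\xi/N)}^5,\qquad\|h\|_\pm=\|m^{\pm1/2}\varpi\hat h\|_{L^2(\R^2)} .
\]
These are spaces of H\"ormander's type \cite[Ch.~10]{Ho}. We have $m(\zeta+\zeta')\lesssim\jp{\zeta'}^2m(\zeta)$ and $\varpi(\zeta+\zeta')\lesssim\jp{\zeta'}^5\varpi(\zeta)$. Hence multiplication by $c$ has norm $O(\int\jp\zeta^6|\hat c|)$ for $\|\cdot\|_\pm$, uniformly in $N$ and $\gamma$.

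\textsc{A right inverse.} Let $G_\tau(x)=-e^{-z|x|}/2z$, where $z^2=\tau-\ii\gamma$ and $\Re z>0$. Then $|G_\tau|,|G_\tau'|\le\frac12$. Let $\beta\in C_c^\infty(\R)$ equal $1$ on $[-2\ell-2,2\ell+2]$. Both $(\beta G_\tau)'$ and
\[
(\pa_{xx}-z^2)(\beta G_\tau)=\delta_0+2\beta'G_\tau'+\beta''G_\tau
\]
are measures of mass at most $C(\ell)$. So the Fourier multiplier $\mathcal E$ with symbol $\widehat{\beta G_\tau}(\xi)$ has symbol $O(1/m)$, and $\|\mathcal EF\|_+\le C(\ell)\|F\|_-$. If $F$ is supported in $|x|\le\ell+1$, then $(\mathcal L+\ii\gamma)\mathcal EF=F$ for $|x|\le\ell$.

\textsc{The linear terms.} Let $\zeta_N=(-N^2,N)$. The map $h\mapsto e^{\ii n\theta}h^\#$ sends the frequency $\zeta$ to $\zeta'=n\zeta_N\pm\zeta$, with the minus sign for $\bar h$. Its norm from $\|\cdot\|_+$ to $\|\cdot\|_-$ is at most $C_n\sup(m(\zeta)m(\zeta'))^{-1/2}$.

We always have $m(\zeta)m(\zeta')\ge\gamma^2$. For $n=\pm1$ we have $m(\zeta)m(\zeta')\ge\gamma N/2$, because $|\xi|+|\xi'|\ge N$. For \eqref{lead}, where $\zeta'=2\zeta_N-\zeta$, we claim that $m(\zeta)m(\zeta')\ge N^2/4$. Indeed, if $|\xi-N|\le N/2$, then $|\xi|,|\xi'|\ge N/2$. Otherwise
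\[
(\tau+\xi^2)+(\tau'+\xi'^2)=2(\xi-N)^2\ge N^2/2 .
\]
It follows that
\[
\|\mathcal E\mathcal Vh\|_+\le\big(C_0|X|+C_1\gamma^{-1/2}\big)\|h\|_+ .
\]
Here $C_0$ depends only on $\lm,T,\ell$, while $C_1$ depends on $v$ but not on $N,\gamma$. We choose $X_0=\min\{1,1/(4C_0)\}$, and then fix $\gamma$ so that $C_1\gamma^{-1/2}\le1/4$.

\textsc{Conclusion.} The norm $\|h\|_*=\|\varpi\hat h\|_{L^2}$ satisfies
\[
\|h\|_-\le\|h\|_*\le\|h\|_+,\qquad\|h_1h_2\|_*\lesssim N^{3/2}\|h_1\|_*\|h_2\|_* .
\]
So the quadratic and cubic terms in \eqref{h} are multilinear maps of norm $O(N^3)$, and the last term is $O(N^{-6})$. For $N$ large, the map sending $h$ to $\mathcal E$ applied to the right side of \eqref{h} is a contraction of a ball $\|h\|_+\le CN^{-6}$.

The fixed point solves \eqref{h} on $[0,T]\times I$. It is smooth: it lies in $H^5(\R^2)$, the right side of \eqref{h} preserves $H^r(\R^2)$ for $r\ge5$, and $\mathcal E$ gains half a derivative because $m\gtrsim\jp\zeta^{1/2}$. For $j\le3$ we have $\|\pa_x^jh\|_{L^\infty}\lesssim N^{j+3/2}\|h\|_*\to0$. In view of \eqref{endN}, the proposition follows with $\alpha=\Gamma(T)-NX$.
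\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:local}}

Fix $s'\in(5/2,s)$. For $r$ small, the set
\[
\mathcal K=\big\{h:\ \|h\|_{L^\infty H^s}+\|h\|_{L^2H^{s+1/2}}+\|h_t\|_{L^2H^{s-3/2}}\le r\big\}
\]
is convex and compact in $CH^{s'}$. For $\tilde h\in\mathcal K$, the matrix $B(\tilde h)$ satisfies \eqref{B} with $\eta\lesssim r$, because $\tilde h_{tx}\in L^2H^{s-5/2}$. By \eqref{F}, $\|F(\tilde h)\|_{L^2H^{-1/2}}\lesssim r^2$.

Let $\mathcal G(\tilde h)$ be the set of all $h\in\mathcal K$ such that $u_*+h$ satisfies \eqref{ends} and
\[
P_{B(\tilde h)}\Lm^sh=F(\tilde h)+\Lm^s(\chi\varphi)\qquad\text{for some $\varphi$ with }\|\varphi\|_{L^2H^{s-1/2}}\le r .
\]
This set is convex. By Lemma \ref{l:lin} it is nonempty when $C(\delta+r^2)\le r$, which holds for $r=2C\delta$ and $\delta$ small.

The graph of $\mathcal G$ is closed. Indeed, along a convergent sequence, $B(\tilde h_n)$ converges strongly in $CH^{s'-1}$, while $\Lm^s\pa_xh_n$ and $\Lm^s\pa_x\tilde h_n$ converge weakly in $L^2H^{-1/2}$. A subsequence of the controls converges weakly, so every term passes to the limit.

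By the Kakutani--Fan--Glicksberg theorem, a map with closed graph from a compact convex subset of a Banach space to its nonempty convex subsets has a fixed point. A fixed point $h\in\mathcal G(h)$ solves \eqref{z}, and it belongs to $CH^s$ by Lemma \ref{l:weak}. This proves existence and the estimate.

If $s>3$, then $u_t\in L^2H^{s-3/2}\subset L^1W^{1,\infty}$. Another solution that agrees with $u$ at some time stays $C^1$-close to $u$ for a short time afterwards. Lemma \ref{l:stab} and a continuation argument give uniqueness. \qed

\subsection{Proof of Theorem \ref{t:global}}

We use the notation of Section \ref{s:damp}, and $R$ now denotes an arbitrary bound for the energy. Write $u\to v$ if a trajectory in $CH^k$, with control in $L^2H^{k-2}$, leads from $u$ to $v$ in some time. Call $u$ and $v$ \emph{equivalent} if $u\to v$ and $v\to u$. For smooth $u$ we have $u\to S_tu$ and $S_t^-u\to u$.

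A critical point $e$ of $H$ is a stationary trajectory. By Theorem \ref{t:local}, it is the centre of an open ball $\mathcal B_e\subset H^k$ in which any two states can be joined in time $1$.

\textsc{Step 1: a dichotomy.} By Proposition \ref{p:smooth}, the critical points with $H\le R$ form a compact set. Cover it by finitely many balls $\mathcal B_e$, and let $\mathcal U$ be their union. By Lemma \ref{l:lasalle} there is $\delta>0$ such that every smooth $u$ with $H(u)\le R$ satisfies
\begin{equation}\label{dich}
S_2u\in\mathcal U\qquad\text{or}\qquad H(S_2u)<H(u)-\delta .
\end{equation}
We may assume the same for $S^-$.

\textsc{Step 2: all smooth states are equivalent.} Sublevel sets and paths are taken in $C^\infty(\T)$. Let $(\Pi_c)$ be the statement that any two points of the same path component of $\{H<c\}$ are equivalent. It is trivially true for $c\le0$. We show that $(\Pi_{c-\delta})$ implies $(\Pi_c)$ for $c\le R$.

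By $(\Pi_{c-\delta})$, each point of $\mathcal W=\{H<c-\delta\}\cup\mathcal U$ has a neighbourhood made of equivalent states. Hence the endpoints of any path in $\mathcal W$ are equivalent.

Let $u,v$ lie in the same component of $\{H<c\}$. By Lemma \ref{l:lasalle}, a subsequence of $S_nu$ converges to a critical point $e$, with $H(e)<c$. For large $n$ in this subsequence, the segment from $S_nu$ to $e$ lies in $\mathcal B_e\cap\{H<c\}$. So $u\to e$, and $e$ lies in the same component as $u$. Using $S^-$, we find a critical point $e'$ in this component with $e'\to v$.

Join $e$ to $e'$ by a path in $\{H<c\}$, and apply $S_2$ to this path. The image has the same endpoints, and by \eqref{dich} it lies in $\mathcal W$. Therefore $u\to e\to e'\to v$. Exchanging $u$ and $v$ gives $(\Pi_c)$.

Thus $(\Pi_R)$ holds for every $R$. Every segment lies in some sublevel set, so all smooth states are equivalent.

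\textsc{Step 3: conclusion.} Choose $R$ larger than the energy of all admissible data. By Lemma \ref{l:rough}, $u_{in}$ reaches in time $1$ a smooth state with $H\le R$. By \eqref{dich}, at most $R/\delta+1$ applications of $S_2$ bring this state into $\mathcal U$. One more unit of time brings it to one of the finitely many centres. In the same way, $u_{end}$ can be reached from one of the centres in bounded time.

By Step 2 any two centres can be joined, and one can wait at a centre for any length of time. This gives $T_0$. If the data are in $H^k$, Lemma \ref{l:rough} gives $u\in L^\infty H^k$ and $f\in L^2H^{k-2}$. Then $u_t\in L^2H^2$, and uniqueness follows from Lemma \ref{l:stab}. \qed

\begin{remark}[Small data in $H^1$, arbitrary time]
Assume only \eqref{quad} and $V=O(|u|^3)$ at the origin. After modifying $g,V$ outside a small ball and adding $\chi|u|^2$ to $V$, we have $H(u)\simeq\|u\|_1^2$. Small data then give damped orbits that stay in that ball. By Proposition \ref{p:smooth} and interpolation, these orbits are small in $H^3$ at time $T/3$. With Theorem \ref{t:local}, this shows that small data in $H^1$ can be joined in any time $T$.
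\end{remark}

\subsection{Proof of Theorem \ref{t:cubic}}

Equation \eqref{nls} is invariant under $u(t)\mapsto\bar u(-t)$, and $0$ is an equilibrium. So it is enough to steer $u_{in}$ to $0$ in time at most $T/2$.

Truncate the potential outside a ball that contains the range of $u_{in}$ in its interior. Lemma \ref{l:rough} then gives a trajectory $u_*$ of the original equation that starts from $u_{in}$ and is smooth on $(0,t_1]$, for some $t_1\le T/6$. Put $u_0=u_*(t_1)$.

Apply Theorem \ref{t:local} with $s=3$, around $u_*$ on $[t_1/2,t_1]$, and around $0$. We get $\delta>0$ such that every state $\delta$-close to $u_0$ in $H^3$ can be reached from $u_{in}$ in time $t_1$, and every state $\delta$-close to $0$ can be steered to $0$ in time $t_1$. It remains to join these two neighbourhoods in a time $T'\le t_1$.

Let $I\subset\R$ be a compact interval of length less than $2\pi$ whose interior projects onto a neighbourhood of $\T\setminus\om$. Let $v_0\in C_c^\infty(\R)$ equal $u_0$ on $I$, and let $v$ be the smooth local solution of \eqref{nls} on the line with datum $v_0$. Choose $Z$ with $\lm Z>0$ such that $v_0=0$ on $I-Z$. Given $\delta'>0$, choose $T'\le t_1$ so small that $\|v(T')\|_{C^3(I-Z)}<\delta'$.

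Take $\ell$ with $I_Z\subset[-\ell,\ell]$, let $X_0$ be given by Proposition \ref{p:shift} for $T',\ell$, and write $Z=nX$ with $|X|\le X_0$. We apply the proposition $n$ times, on the intervals $I_{(n-1)X},\dots,I_X,I$. Each time we use the solution produced by the previous step, and the tolerance $\delta'/n$. The result is a smooth solution $u$ on $[0,T']\times I$ with
\[
\|u(0)-u_0\|_{C^3(I)}<\delta',\qquad\|u(T')\|_{C^3(I)}<2\delta' .
\]
Let $\beta$ be a fixed cut-off, supported in the interior of $I$ and equal to $1$ near $\T\setminus\om$. Then $\beta u+(1-\beta)(1-t/T')u_0$ is a smooth trajectory on $\T$. For $\delta'$ small it joins the two neighbourhoods. \qed

\subsection{Proof of Proposition \ref{p:obst}}

We use the test function method. Fix a smooth $\phi\ge0$, supported outside $\overline\om$, with $\int\phi=1$ and $|\phi''|\le C\sqrt\phi$. A multiple of the fourth power of a cut-off has these properties.

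$(i)$ Let $G=-u_1^2u_2-\frac13u_2^3$. Outside $\om$ we have $\pa_tu_1=\pa_{xx}u_2+|u|^2$. Hence $y=\int\phi u_1$ satisfies
\[
y'=\int\big(\phi''u_2+\phi|u|^2\big)\ge y^2-C .
\]
If $y(0)>\sqrt C$, then $y$ is increasing, whatever the control.

$(ii)$ Let $\gamma>0$ be smooth and nondecreasing, with $\gamma(r)=r^{-2}$ for $r\le-2$ and $\gamma(r)=1$ for $r\ge-1$. Let $V\ge0$ be smooth, with $V(r)=0$ for $r\le1$ and $V(r)=r^3$ for $r\ge2$. Take
\[
L=\tfrac12\big(\gamma(u_1)p_1^2+p_2^2\big)+V(u_1).
\]
The metric is complete because $\int\sqrt\gamma$ diverges at both ends of $\R$, and $G$ vanishes near the origin. The function $\kappa(r)=\int_{-\infty}^r\gamma$ satisfies $\kappa^2\le V'+C$. Outside $\om$,
\[
\pa_tu_2=-\pa_{xx}[\kappa(u_1)]+\tfrac12\gamma'(u_1)(\pa_xu_1)^2+V'(u_1).
\]
Hence $\frac d{dt}\int\phi u_2\ge\int\big(\phi V'(u_1)-\phi''\kappa(u_1)\big)\ge-C$. So $\int\phi u_2$ needs a time at least $M/C$ to go from $M$ to $0$. \qed

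\section{Appendix A. Commutator estimates}\label{s:A}

\begin{lemma}\label{l:comm}
Let $s>5/2$.

$(i)$ $\|\Lm^s(ab_x)-\pa_x(a\Lm^sb)\|_{-1/2}\lesssim\|a\|_{s-1}\|b\|_{s-1/2}+\|a\|_{s-1/2}\|b\|_{s-1}$.

$(ii)$ Let $r\in\{0,\frac12\}$, and let $\mathsf M$ be a Fourier multiplier whose symbol satisfies $|m|+\jp\xi|m'|\lesssim\jp\xi^{-r}$. Then $\|[\mathsf M,a]b\|_{1/2+r}\lesssim\|a\|_{s-1}\|b\|_{-1/2}$.
\end{lemma}

\begin{proof}
Let $\zeta,\eta$ be the frequencies of $a,b$, and let $\xi=\zeta+\eta$. We have
\begin{align*}
\jp\xi^{-1/2}\big|\jp\xi^s\eta-\xi\jp\eta^s\big|&\lesssim\jp\zeta\jp\eta^{s-1/2}+\jp\zeta^{s-1/2}\jp\eta,\\
\jp\xi^{1/2+r}|m(\xi)-m(\eta)|&\lesssim\jp\zeta\jp\eta^{-1/2}.
\end{align*}
For $|\zeta|\le|\eta|/2$ these follow from the mean value theorem. Otherwise $\jp\xi,\jp\eta\lesssim\jp\zeta$, and we estimate the two terms of each difference separately. We conclude by Young's inequality for convolutions and the bound $\sum\jp\zeta|\hat a(\zeta)|\lesssim\|a\|_{s-1}$.
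\end{proof}

\section{Appendix B. Uniqueness and stability}\label{s:B}

The next lemma is an instance of the classical relative energy method.

\begin{lemma}\label{l:stab}
Let $\nu(x)\ge0$ be smooth, and let $M(u)$ be a smooth positive definite symmetric matrix. Let $u,v\in CH^3$, with $u_t,v_t\in L^2H^1$, solve $\pa_tu=(J-\nu M(u))\nabla H(u)+f$ with the same $f$. Assume that $u_t\in L^1W^{1,\infty}$, and that $L_{pp}\ge c_0>0$ on the segments from $(x,u,u_x)$ to $(x,v,v_x)$. Then
\[
\|v(t)-u(t)\|_1\le C\|v(0)-u(0)\|_1,
\]
where $C$ depends only on $T$, $c_0$, the coefficients and the norms just listed.
\end{lemma}

\begin{proof}
Let $h=v-u$ and $y=\nabla H(v)-\nabla H(u)$. For $K$ large,
\[
\mathcal D=H(v)-H(u)-\langle\nabla H(u),h\rangle+K\|h\|^2\simeq\|h\|_1^2,
\]
and
\[
\mathcal D'=\langle y,h_t\rangle+\langle y-H''(u)h,u_t\rangle+2K\langle h,h_t\rangle .
\]
We have $h_t=Jy-\nu M(v)y-\nu(M(v)-M(u))\nabla H(u)$. Hence
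\[
\langle y,h_t\rangle\le-c\int\nu|y|^2+C\int\nu|y||h|\lesssim\|h\|^2,\qquad\|h_t\|_{-1}\lesssim\|h\|_1 .
\]
By Taylor's formula, the second term of $\mathcal D'$ is $O(\|u_t\|_{W^{1,\infty}}\|h\|_1^2)$. Gronwall's lemma concludes the proof.
\end{proof}

\end{document}
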